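\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\nn}{\mathbf n}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\ee}{\mathfrak e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}
\title[Point concentration of energy for wave maps]{Loop collapse and point
concentration of energy for wave maps in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth wave maps from $\R^{1+n}$ to $\Sp^2$, for every
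$n\ge3$, whose energy density develops a Dirac mass at the first singular
time. The data are $C^\infty$ and constant outside a compact set, and the
Dirac mass carries all but an arbitrarily small part of the energy. In
particular, in supercritical dimensions the energy in a backward light cone
need not tend to zero. For $n=3$ the energy is carried by a circular loop of
harmonic spheres which shrinks to a point at a speed approaching that of
light. More generally, the concentration set may be any finite disjoint
union of points and round spheres of codimension two, with prescribed
energies. The terminal map is smooth on all of $\R^n$. We determine the
profile and the blow-up rate, and we obtain a weak continuation that is
smooth at all later times and loses exactly the concentrated energy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In three or more space dimensions a wave map needs no energy to form a
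singularity. A self-similar solution blowing up at time $T$ has energy of
order $(T-t)^{n-2}$ in the backward light cone, and it converges strongly in
the energy space. We ask whether a smooth wave map can nevertheless bring a
positive amount of energy to a single point. The answer determines whether
the conserved energy gives any compactness at an isolated singularity, and
whether a weak solution can lose energy there. To our knowledge the question
was open in every dimension $n\ge3$.

We show that such concentration occurs, and that it can involve nearly all
of the energy. The solutions are far from self-similar. For $n=3$, their
energy lies in an exponentially thin tube around a circle of radius
$\sin(T-t)$.

Let $g$ be the Minkowski metric on $\R^{1+n}$ and
$\Box=\partial^\mu\partial_\mu=-\partial_t^2+\Delta$. A map $u$ with values
in $\Sp^2\subset\R^3$ is a wave map if
\begin{equation}\label{eq:wm}
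\mathcal E(u):=\Box u+(\partial^\mu u\cdot\partial_\mu u)u=0.
\end{equation}
Equivalently, $\partial^\mu(u\times\partial_\mu u)=0$, and this form defines
weak solutions. The energy density is
\[
e(u)=\tfrac12\bigl(|\partial_tu|^2+|\nabla u|^2\bigr).
\]
Its integral is constant for smooth solutions that equal the north pole
$P=(0,0,1)$ outside a compact set.

\subsection{Main results}

Theorem~\ref{thm:main} prescribes the limiting energy measure.
Theorems~\ref{thm:profile} and~\ref{thm:continuation} describe the approach
to a point singularity and the continuation past it.

\subsubsection{Concentration with prescribed location and energy}

If $\Gamma\subset\R^n$ is a point or a round sphere of dimension $n-2$, we
write $\sigma_\Gamma$ for its uniform probability measure and $|\Gamma|$ for
its $(n-2)$-dimensional area. For a point, $\sigma_\Gamma$ is the Dirac mass
and $|\Gamma|=0$.

\begin{theorem}\label{thm:main}
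Let $n\ge3$. Let $\Gamma_1,\dots,\Gamma_q\subset\R^n$ be pairwise disjoint,
each a point or a round sphere of dimension $n-2$. Let $E_i>0$ satisfy
$E_i\ge4\pi|\Gamma_i|$. For every integer $k\ge1$ and every $\eta>0$ there
are $T>0$, a smooth wave map $u:[0,T)\times\R^n\to\Sp^2$ and a smooth map
$u_*:\R^n\to\Sp^2$, both equal to $P$ outside a fixed compact set, such that
$\|u_*-P\|_{H^k}<\eta$ and the following hold as $t\uparrow T$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $(u,\partial_tu)(t)\to(u_*,0)$ in
$C^\infty_{\rm loc}(\R^n\setminus\bigcup_i\Gamma_i)$.
\item In the sense of Radon measures,
\begin{equation}\label{eq:measure}
e(u(t))\,dx\overset{*}{\rightharpoonup}
\tfrac12|\nabla u_*|^2dx+\sum_{i=1}^qE_i\,\sigma_{\Gamma_i}.
\end{equation}
\end{enumerate}
In particular, for any $0<E<E'$ there is a smooth wave map of energy less
than $E'$ whose energy measure at the first singular time has an atom of
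mass $E$.
\end{theorem}

\begin{remark}
The same solutions are wave maps into any target containing a totally
geodesic round two-sphere, such as $\Sp^l$ with $l\ge2$ or
$\mathbb{CP}^l$. We make no claim of stability. The construction selects the
terminal map $u_*$ and uses rotational symmetry near each $\Gamma_i$.
\end{remark}

\subsubsection{The singular profile and weak continuation}

Write $m=n-2$, $x=(x',z)\in\R^{m+1}\times\R$ and $\rho=|x'|$. Let
\[
\Pi(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2}\in\C\times\R,
\qquad Q(Y)=\Pi(1/Y),\quad Y=Y_1+iY_2\in\C.
\]
The map $Q$ is a conformal harmonic sphere of energy $4\pi$ with
$Q(\infty)=P$. By scaling, we may normalize the mass of the atom.

\begin{theorem}\label{thm:profile}
Let $q=1$, $\Gamma_1=\{0\}$ and $E_1=4\pi|\Sp^m|$. Let $R$ solve
$R'=\sqrt{1-R^{2m}}$, $R(0)=0$, and put $s=T-t$. For every $p\ge p_0(n)$, the
solution in Theorem~\ref{thm:main} can be chosen with the following
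properties as $s\downarrow0$, where $\lambda=\exp(-s^{-p})$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textbf{Profile and rate.} At the points
$\rho=R(s)+\lambda R(s)^mY_1$, $z=\lambda Y_2$, one has $u(t,x)\to Q(Y)$
locally uniformly in $Y$. Moreover,
\[
\|\nabla u(t)\|_{L^\infty}=(2+o(1))\,s^{-m}\exp(s^{-p}).
\]
\item \textbf{Concentration near the light cone.} For each $c<1$,
\[
\int_{|x|<s}e(u(t))\,dx\to E_1,\qquad \int_{|x|<cs}e(u(t))\,dx\to0.
\]
\item \textbf{Norms above the energy.} For every $r>1$,
$\|(u-P,\partial_tu)(t)\|_{H^r\times H^{r-1}}\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:continuation}
In Theorem~\ref{thm:main}, take $k\ge n$ and $\eta$ small. The constructed
solution extends to a weak wave map on $[0,\infty)\times\R^n$ that is smooth
outside $\{T\}\times\bigcup_i\Gamma_i$ and satisfies
\begin{equation}\label{eq:defect}
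\partial_te(u)-\dv_x(\partial_tu\cdot\nabla u)
=-\delta_T\otimes\sum_iE_i\,\sigma_{\Gamma_i}.
\end{equation}
It has a second weak extension to $[0,2T]$, smooth outside the same set, for
which the left side of \eqref{eq:defect} vanishes.
\end{theorem}

\subsection{Relation to previous work}

\subsubsection{Supercritical wave maps}

Shatah \cite{Shatah} found self-similar blow-up for maps from $\R^{1+3}$ to
$\Sp^3$ and constructed global weak solutions. See \cite{Donninger} for the
stability theory of this blow-up. Ghoul--Ibrahim--Nguyen \cite{GIN}
constructed type~II blow-up for $n\ge7$. In these examples the energy in the
backward cone tends to zero. Nonuniqueness of weak solutions is known from
\cite{STZ,Widmayer}. The new feature of Theorem~\ref{thm:continuation} is
the loss of a prescribed amount of energy at one spacetime point.

\subsubsection{Bubbling in two dimensions}

For $n=2$ the energy is scale invariant, and blow-up requires the
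concentration of a harmonic sphere \cite{Struwe,ST}. Examples were
constructed by Krieger--Schlag--Tataru \cite{KST}, Rodnianski--Sterbenz
\cite{RS} and Rapha\"el--Rodnianski \cite{RR}. Recent work produces bubble
trees \cite{KP} and treats other targets \cite{Spheres}. Adding dummy
variables to such a solution gives concentration along a plane of
codimension two, but the energy in each backward cone is then
$O((T-t)^{n-2})$.

From \cite{KST} we take the principle of prescribing the scale and
correcting the error alternately near and far from the bubble. The idea that
the radiation governs the scale of a degree one bubble, and can be chosen to
produce a given scale, appears in Jendrej--Lawrie--Rodriguez \cite{JLR} and
Pillai \cite{Pillai}. Our radiation is smooth. For planar equivariant maps
of degree at least two, Jendrej--Yin--Zhao \cite{JYZ} show that this is
impossible.

\subsubsection{Strings and collapsing rings}

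For semilinear wave equations with a small parameter, concentration along
timelike minimal surfaces was proved by Jerrard \cite{Jerrard},
Czubak--Jerrard \cite{CJ} and del Pino--Jerrard--Musso \cite{DJM}. Our use
of Fermi coordinates, joined to Cartesian time away from the surface,
follows these papers. There the thickness is fixed by the equation and the
surface stays regular. Here the thickness tends to zero dynamically, and the
solution is followed into the singular point of the surface. The collapse of
a circular string is familiar in cosmology \cite{Hawking}. For the focusing
Schr\"odinger equation, Merle--Rapha\"el--Szeftel \cite{MRS} constructed
rings that concentrate mass at a point. Constructing a solution backwards
from its singular time by compactness goes back to Merle \cite{Merle}.

\subsection{Mechanism and proof strategy}

Take $n=3$. A thin tube with cross section $Q$ behaves as a relativistic
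string of tension $4\pi$. A circular string of radius $R$ and Lorentz factor
$\gamma$ has energy $8\pi^2R\gamma$. As it collapses, $\gamma$ grows like
$1/R$ and the energy is retained. The description remains valid up to the
collapse only if the thickness $\lambda$ decreases much faster than the
radius. We force this by incoming radiation. The choice
$\lambda=\exp(-s^{-p})$ allows that radiation to be smooth, and it makes
every geometric degeneracy negligible compared with a power of $\lambda$.

\medskip\noindent\emph{Step 1. Expand near the string.}
We solve the equation to all orders in $\lambda$ and in the distance from
the string. The only obstructions come from translations of the bubble at
the first two orders. Minimality removes the first and parity removes the
second, so no parameter has to be modulated.

\medskip\noindent\emph{Step 2. Remove the outer error without disturbing
the string.}
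Cutting off the expansion leaves a smooth error that is flat at the string.
Its retarded wave would perturb the bubble. We cancel the whole Taylor
series of this wave on the string by free waves that are polynomial in
$\rho^2$. They are obtained by treating $z$ as the evolution variable.
Iteration reduces the error to $O(\lambda^\infty)$.

\medskip\noindent\emph{Step 3. Bound the linearized flow.}
The linearized potential has size $\lambda^{-2}$ and varies quickly. We use
a multiplier that moves with the string and dilates with the bubble. It
annihilates the leading profile and is conformal in the normal plane. The
resulting energy estimate loses only a fixed power of $\lambda$.

\medskip\noindent\emph{Step 4. Solve from the singular time.}
The error decays faster than this loss. An exact solution is therefore
obtained as a limit of solutions that agree with the approximate one near
the singular time.

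\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:geometry} introduces the coordinates and scales.
Sections~\ref{sec:inner} and~\ref{sec:outer} build the approximate solution.
Section~\ref{sec:energy} proves the linear estimate, and
Section~\ref{sec:limit} proves the three theorems.

\section{Geometry of the collapsing string}\label{sec:geometry}

The equation is reversible. Until the final subsection, $t>0$ denotes the
time remaining before collapse. We work up to a small time $T$, which is
decreased finitely many times. The symbol $\partial^\alpha$ denotes a
Cartesian derivative in $(t,x)$. A function is \emph{symmetric} if it
depends only on $(t,\rho,z)$. We fix an even $\chi\in C_c^\infty((-2,2))$
with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

In stereographic coordinates, $\mathcal E(\Pi(w))=d\Pi_w\mathcal W(w)$, where
\begin{equation}\label{eq:W}
\mathcal W(w)=\Box w-\frac{2\bar w}{1+|w|^2}\,\partial^\mu w\,\partial_\mu w,
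\qquad \mathcal W(1/\zeta)=-\zeta^{-2}\mathcal W(\zeta).
\end{equation}

\subsection{Fermi coordinates and a global foliation}

Fix $R_0\in[0,1]$, and let
\[
R''=-mR^{2m-1},\qquad R(0)=R_0,\qquad R'(0)=(1-R_0^{2m})^{1/2}.
\]
Put
\[
\Gamma=\{\rho=R_0,\ z=0\},\qquad \delta(x)=\dist(x,\Gamma),\qquad
\Sigma=\{t>0,\ \rho=R(t),\ z=0\}.
\]
Collapse to a point corresponds to $R_0=0$. Set $\beta=R'$, $\gamma=R^{-m}$
and $\kappa=-m\gamma/R$. Then
\[
1-\beta^2=\gamma^{-2},\qquad \gamma'=\kappa\beta,\qquad(\gamma\beta)'=\kappa.
\]
For small $t$ we have $ct\le R\le1$, and hence
$|R(t)-R_0|\le t-c't^{2m+1}$. A function of one positive variable is
\emph{tempered} if it and each of its derivatives are bounded by a negative
power of that variable. The functions $R^{\pm1},\beta,\gamma,\kappa$ are
tempered.

On the tube $\mathcal T=\{|y|\le\tau^{3m+4}\}$ use the coordinates $(\tau,y)$
given by
\begin{equation}\label{eq:fermi}
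t=\tau+\gamma\beta y_1,\qquad \rho=R+\gamma y_1,\qquad z=y_2,
\end{equation}
with $R,\beta,\gamma$ evaluated at $\tau$. Differentiation gives
\begin{equation}\label{eq:metric}
g=-N^2d\tau^2+dy^2+\rho^2g_{\Sp^m},\qquad
N=\frac{1+\kappa y_1}{\gamma},\qquad dy_1=\gamma(d\rho-\beta\,dt).
\end{equation}
The volume density is
\begin{equation}\label{eq:minimal}
N\rho^m=R^{2m}\Theta(\kappa y_1),\qquad
\Theta(s)=(1+s)(1-s/m)^m=1+O(s^2).
\end{equation}
The absence of a linear term in $\Theta$ expresses the minimality of
$\Sigma$. Taylor's formula also gives, on $\mathcal T$,
\begin{equation}\label{eq:contraction}
\rho-R(t)=\gamma^{-1}y_1\bigl(1+O(\gamma^3|y_1|)\bigr)
=\gamma^{-1}y_1(1+o(1)).
\end{equation}

\begin{lemma}\label{lem:foliation}
The tube $\mathcal T$ lies in $\{\delta<t\}$. The function $\tau$ extends to
all $x\in\R^n$, with $t=\tau+O(\tau^{2m+3})$, so that its level sets
$S_\tau$ are spacelike graphs which are flat outside a compact set. Let
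$\nn$ be their future unit normal and $N=(-g(\nabla\tau,\nabla\tau))^{-1/2}$.
Then $N^{\pm1}$, $\nn$ and the changes of variables
$(t,x)\leftrightarrow(\tau,x)$ have derivatives of each order bounded by
$O(\tau^{-C})$, with an exponent depending only on $n$ and the order.
\end{lemma}

\begin{proof}
On $\mathcal T$ we have $\gamma|y|=O(\tau^{2m+4})$. The first assertion thus
follows from $|R(\tau)-R_0|\le\tau-c'\tau^{2m+1}$.

Choose $\Phi\in C_c^\infty((-4,4))$ with $\Phi(s)=s$ for $|s|\le1$ and
$|\Phi'|\le1$. Put $\ell=\tau^{2m+3}$ and define $\tau$ by
\[
t=\tau+h(\tau,x),\qquad
h=\beta(\tau)\,\ell\,\Phi\Bigl(\frac{\rho-R(\tau)}{\ell}\Bigr).
\]
Since $4\ell<R$, the function $h$ is smooth. The definition agrees with
\eqref{eq:fermi} on $\mathcal T$. Moreover,
\[
1+\partial_\tau h=1-\beta^2\Phi'+O(\tau^{2m+2})\ge c\tau^{2m},\qquad
1-|\nabla_xh|^2\ge1-\beta^2\ge c\tau^{2m}.
\]
Hence $(\tau,x)$ are coordinates and the slices are spacelike. The bounds
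follow from
\[
\nn=\frac{\partial_t+\nabla_xh\cdot\nabla_x}{(1-|\nabla_xh|^2)^{1/2}},\qquad
N=\frac{1+\partial_\tau h}{(1-|\nabla_xh|^2)^{1/2}}.\qedhere
\]
\end{proof}

\subsection{Scales}

Define
\[
\lambda=\exp(-\tau^{-p}),\quad \omega=\frac{\lambda'}\lambda=p\tau^{-p-1},
\quad\Omega=\gamma\omega,\quad M=\frac\omega N,\quad r_0=e^{-1/\tau}.
\]
Let $X_0=N\nn$. This field equals $\partial_\tau$ in the coordinates
\eqref{eq:fermi}. An \emph{adapted frame} is an orthonormal frame containing
$\nn$. By Lemma~\ref{lem:foliation} there is $p_0(n)\ge3m+4$ such that, for
$p\ge p_0$ and small $\tau$, in adapted frames
\begin{equation}\label{eq:p}
|\mathcal L_{X_0}g|+|X_0\log N|\le\omega,\qquad
\text{and the frame vectors have Euclidean length at most }M.
\end{equation}
We fix such a $p$. Then $r_0=\lambda^{o(1)}$, while $r_0$ is smaller than
every power of $\tau$. We use the nested regions
\[
\mathcal I=\{|y|\le2r_0\}\subset
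\mathcal C_0=\{\Omega|y|\le\tfrac1{20}\}\subset
\mathcal C=\{\Omega|y|\le1\}\subset\mathcal T.
\]
On $\mathcal T$ we have $M/\Omega\to1$ and $|\kappa|\le\Omega$. Set
\[
Y=y/\lambda,\qquad \jY=(1+|Y|^2)^{1/2},\qquad d=\lambda\jY,\qquad
Q_\lambda=Q(Y).
\]
In the tube, $\partial_\tau$ is taken at fixed $y$. The bubble satisfies
\begin{equation}\label{eq:Q}
\partial_{y_i}Q_\lambda\cdot\partial_{y_j}Q_\lambda=V_0\delta_{ij},\qquad
V_0=\frac{4\lambda^2}{d^4},\qquad
|\partial_\tau Q_\lambda|\le C\frac{\omega\lambda}{d},\qquad
(\partial_\tau+\omega y\cdot\nabla_y)Q_\lambda=0.
\end{equation}
A function is $O(\lambda^\infty)$ if it and all its Cartesian derivatives
are $O(\lambda^K)$ for every $K$. Since $t/\tau\to1$, it does not matter
here whether $\lambda$ is evaluated at $t$ or at $\tau$.

\section{The inner expansion}\label{sec:inner}

We seek a map $Q(\zeta)$ with $\zeta$ close to $Y$. We first invert the
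linearized harmonic map operator on functions with complete expansions at
infinity. We then sum the resulting formal series.

\subsection{The model operator}

For $k\in\mathbb Z$, let $\mathcal S^k$ consist of the finite sums of
functions $a(\tau)f(|Y|)e^{il\theta}$, where $Y=|Y|e^{i\theta}$ and $a$ is
tempered. We require that $f(|Y|)e^{il\theta}$ be smooth on $\C$ and that
\[
f(s)\sim\sum_{j\le k}s^jp_j(\log s)\qquad(s\to\infty),
\]
with polynomials $p_j$, the expansion being termwise differentiable. These
classes are closed under conjugation, and
$\mathcal S^k\mathcal S^{k'}\subset\mathcal S^{k+k'}$. The Wirtinger
derivatives $\partial,\bar\partial$ in $Y$ lower $k$ by one. Put $H=1+|Y|^2$
and
\[
\mathcal A\varphi=H\Delta_Y\varphi-8\bar Y\bar\partial\varphi
=4H^3\partial\bigl(H^{-2}\bar\partial\varphi\bigr).
\]

\begin{lemma}\label{lem:model}
Let $F\in\mathcal S^{j+1}$. Suppose that $j\ge3$, or that $j=2$ and $F$ is
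odd in $Y$. Then $\mathcal A\varphi=F$ has a solution
$\varphi\in\mathcal S^{j+1}$, which is independent of $\tau$ if $F$ is.
\end{lemma}
\begin{proof}
Let $f(s)e^{il\theta}\in\mathcal S^k$. The equation
$\bar\partial(f_1(s)e^{i(l-1)\theta})=f(s)e^{il\theta}$ is solved by
\[
f_1(s)=2s^{l-1}\int_0^sr^{1-l}f(r)\,dr.
\]
Since $s^{-|l|}f$ is smooth and even, so is $s^{-|l-1|}f_1$. The solution is
therefore smooth on $\C$. At infinity, $f_1$ is a constant multiple of
$s^{l-1}$ plus an expansion of degree $k+1$. If $l\ge1$, we remove the first
term by subtracting a multiple of the holomorphic function $Y^{l-1}$. If
$l\le0$, that term has degree at most $k+1$, provided that $k\ge-2$, or that
$k=-3$ and $l\ne0$. In these cases $\bar\partial$ can thus be inverted from
$\mathcal S^k$ to $\mathcal S^{k+1}$. By conjugation, so can $\partial$.

Now $H^{-3}F/4\in\mathcal S^{j-5}$, and this function has no mode $l=0$ when
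$F$ is odd. Invert $\partial$, multiply by $H^2$ to obtain an element of
$\mathcal S^j$, and invert $\bar\partial$.
\end{proof}

\subsection{Solution to infinite order}

For a function $f(\tau,y)$ on $\mathcal I$, write $f=O_*(A)$ if for all
$a,b$ there is $C$ such that
\[
|\partial_\tau^a\partial_y^bf|\le C\tau^{-C}A\,d^{-|b|}.
\]
Since $\log\jY\le\tau^{-p}$ on $\mathcal I$, elements of $\mathcal S^k$ are
$O_*(\jY^k)$.

\begin{proposition}\label{prop:inner}
There is a smooth function $\zeta=O_*(\jY)$ on $\mathcal I$ with
$|\zeta-Y|\le\jY/4$ such that
\begin{align}
\mathcal W(\zeta)&=O_*(\lambda^{-2}\jY^{-1}d^K)&&\text{for every }K,
\label{eq:inner-res}\\
|\partial_\tau^a\partial_y^b(Q(\zeta)-Q_\lambda)|
&\le C\omega^a\Omega^2d^{2-|b|}&&\text{for }a+|b|\le1.\label{eq:inner-sharp}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. The formal series.}
By \eqref{eq:metric} and \eqref{eq:minimal}, the expression
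$\mathcal F(\zeta)=\lambda^2(1+|\zeta|^2)\mathcal W(\zeta)$ equals
\begin{multline}\label{eq:poly}
(1+|\zeta|^2)\Bigl[\Delta_Y\zeta+\lambda^2\bigl(c_1y_1\partial_{y_1}\zeta
-N^{-2}\partial_\tau^2\zeta-c_2\partial_\tau\zeta\bigr)\Bigr]\\
-2\bar\zeta\Bigl[\nabla_Y\zeta\cdot\nabla_Y\zeta
-\lambda^2N^{-2}(\partial_\tau\zeta)^2\Bigr],
\end{multline}
where
\[
c_1=\kappa^2\frac{\Theta'(s)}{s\Theta(s)}\Big|_{s=\kappa y_1},\qquad
c_2=(N\rho^m)^{-1}\partial_\tau(N^{-1}\rho^m).
\]
Each of $c_1,c_2,N^{-2}$ is a finite sum of tempered functions times
functions of $\kappa y_1$ analytic near zero. For $c_1$ this uses
$\Theta'(0)=0$. At $y=0$ we have $c_2=0$, because $\gamma R^m=1$.

Expand these coefficients in powers of $y_1=\lambda Y_1$. Let $\mathcal G_k$
be the space of formal series $\sum_{j\ge0}\lambda^j\varphi_j$ with
$\varphi_j\in\mathcal S^{j+k}$. The derivative $\partial_\tau$ acts by
\[
\partial_\tau\bigl(\lambda^j\varphi(\tau,Y)\bigr)
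=\lambda^j\bigl(\varphi_\tau+\omega(j-Y\cdot\nabla_Y)\varphi\bigr).
\]
Thus $\partial_\tau$, $y_1\partial_{y_1}$ and multiplication by the
coefficients preserve $\mathcal G_k$. The operator $\nabla_Y$ and
multiplication by $\lambda$ each lower $k$ by one. Hence $\mathcal F$ maps
$\mathcal G_1$ to itself.

Insert $Y+\sum_{j\ge2}\lambda^j\zeta_j$ with $\zeta_j\in\mathcal S^{j+1}$.
Since $\Delta_YY=\nabla_YY\cdot\nabla_YY=0$, the terms of orders zero and
one vanish. The coefficient of $\lambda^j$ is $\mathcal A\zeta_j+F_j$, where
$F_j\in\mathcal S^{j+1}$ depends only on the earlier terms. In particular,
\[
F_2=\Theta''(0)\kappa^2HY_1-\gamma^2(\omega^2-\omega')HY+2\Omega^2|Y|^2Y
\]
is odd. Lemma~\ref{lem:model} determines all the $\zeta_j$ successively. The
three coefficients in $F_2$ are $O(\Omega^2)$, with derivatives
$O(\Omega^2/\tau)$. Solving for the three terms separately, we obtain
\begin{equation}\label{eq:zeta2}
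|\partial_\tau^a\partial_y^b(\lambda^2\zeta_2)|
\le C\omega^a\Omega^2d^{2-|b|}\jY^{3/2},\qquad a+|b|\le1.
\end{equation}
The extra half power of $\jY$ absorbs the logarithms.

\emph{Step 2. Summation.}
Set
\[
\zeta=Y+\sum_{j\ge2}\chi(\tau/\tau_j)\lambda^j\zeta_j.
\]
The $j$th term is $O_*(d^j\jY)$, uniformly in $\tau_j$. On $\mathcal I$ we
have $d\le3e^{-1/\tau}$. We may therefore choose $\tau_j\downarrow0$ so that
\begin{equation}\label{eq:borel}
|\partial_\tau^a\partial_y^b(\chi(\tau/\tau_j)\lambda^j\zeta_j)|
\le2^{-j}d^{j-\frac12-|b|}\jY,\qquad a+|b|\le j.
\end{equation}
Restrict to small $\tau\le\tau_2$. Then $\zeta=O_*(\jY)$ and
$|\zeta-Y|\le\jY/4$. By \eqref{eq:borel}, the bound \eqref{eq:zeta2} also
holds for $\zeta-Y$. Since $|\nabla^iQ(Y)|\le C\jY^{-1-i}$ for $i=1,2$, the
formula
\[
Q(\zeta)-Q(Y)=\int_0^1dQ\bigl(Y+s(\zeta-Y)\bigr)(\zeta-Y)\,ds
\]
and its first derivatives give \eqref{eq:inner-sharp}.

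Fix $K\ge2$. For $\tau\le\tau_K$, the function $\zeta$ differs from the
formal series truncated at order $K$ by $O_*(d^K\jY)$. In \eqref{eq:poly}
all terms of order at most $K$ cancel. The terms of higher order, the Taylor
remainders of the coefficients and the contribution of this difference are
all $O_*(d^K\jY)$. For $\tau\ge\tau_K$ the same bound is trivial, since $d$
is bounded below. Division by $\lambda^2(1+|\zeta|^2)$ proves
\eqref{eq:inner-res}.
\end{proof}

\section{Radiation and the approximate solution}\label{sec:outer}

We now correct the error made by cutting off the inner expansion. The
corrections are flat at the string, so they leave that expansion intact.

Work in the truncated cone $\mathcal D=\{0\le t\le T,\ |x|\le3-t\}$, and put
\[
\Lambda=\lambda(|t|+|z|),\qquad \varrho=\lambda(t)+|\rho-R(t)|+|z|.
\]
Here $\lambda(s)=\exp(-s^{-p})$ and $\lambda(0)=0$. On $\mathcal T$ we have
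$\Lambda=\lambda^{1+o(1)}$. On $\mathcal I$ we have
$\lambda(t)/\lambda(\tau)\to1$, and \eqref{eq:contraction} gives
$c\tau^md\le\varrho\le Cd$.

For real $k\ge1$, let $\mathcal Z_k$ be the space of symmetric functions
$f\in C^\infty(\mathcal D;\C)$ such that
\[
|\partial^\alpha f|\le C_{\alpha,K,\varepsilon}\,
\Lambda^{k-\varepsilon}\varrho^K
\qquad\text{for all }\alpha,\ K\ge0,\ 0<\varepsilon<1.
\]
Put $\mathcal Z_\infty=\bigcap_k\mathcal Z_k$. A function that is smooth off
$\{0\}\times\Gamma$ and obeys these bounds extends smoothly across that set.

\subsection{Linear waves that are flat at the string}

\begin{proposition}\label{prop:flat}
Let $f\in\mathcal Z_k$ vanish in a neighbourhood of $\Sigma$. There is
$v\in\mathcal Z_k$ with $\Box v=f$ in $\mathcal D$ and
$\partial_tv|_{t=0}=0$.
\end{proposition}

\begin{proof}
\emph{Step 1. The retarded solution.}
Let $\Box v^0=f$ with zero data at $t=0$. Then $v^0$ is smooth and
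symmetric. By Duhamel's principle and the formula of spherical means, each
derivative of $v^0$ at a point is bounded by finitely many derivatives of
$f$ on the past cone of that point. On this cone $t+|z|$ is largest at the
vertex. Consequently
\begin{equation}\label{eq:weight}
|\partial^\alpha v^0|\le C_{\alpha,\varepsilon}\Lambda^{k-\varepsilon}.
\end{equation}

\emph{Step 2. Free waves with prescribed Taylor coefficients.}
Near $\Sigma$, use the coordinates $(t,\xi,z)$ with $\xi=\rho^2-R(t)^2$. Put
\[
a_j(t)=\frac1{j!}\partial_\xi^jv^0\big|_{\xi=z=0},\qquad
b_j(t)=\frac1{j!}\partial_\xi^j\partial_zv^0\big|_{\xi=z=0}.
\]
Since $\partial_\xi=(2\rho)^{-1}\partial_\rho$ and $R\ge ct$, all
derivatives of $a_j,b_j$ are $O(\lambda(t)^{k-\varepsilon})$. For
$0<t_j\le T/2$, consider the problem on $\R^{1+n}$
\begin{equation}\label{eq:sideways}
\Box G_j=0,\qquad
(G_j,\partial_zG_j)\big|_{z=0}
=\chi(t/t_j)\bigl(a_j(|t|),b_j(|t|)\bigr)\bigl(\rho^2-R(|t|)^2\bigr)^j.
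\end{equation}
The data are polynomials in $\rho^2$ whose coefficients are smooth even
functions of $t$. The ansatz $G_j=\sum_{i=0}^j\rho^{2i}G_{j,i}(t,z)$ turns
the equation into the triangular system
\[
(\partial_z^2-\partial_t^2)G_{j,i}=-(2i+2)(2i+m+1)G_{j,i+1},\qquad
G_{j,j+1}=0.
\]
We solve it by d'Alembert's formula, with $z$ as the evolution variable.
The solution is even in $t$. A point $(t',z')$ in the triangle of dependence
of $(t,z)$ satisfies $|t'-t|\le|z|-|z'|$, and so $|t'|+|z'|\le|t|+|z|$. Thus
$G_j$ satisfies \eqref{eq:weight} on $\mathcal D$.

For $j\ge1$, each derivative of the coefficients of the data is bounded by
\[
C\lambda(2t_j)^{\frac1{4j}}\lambda(|t|)^{k-\frac1{2j}},
\]
with $C$ independent of $t_j$. We can therefore choose $t_j\downarrow0$ so
that
\[
|\partial^\alpha G_j|\le2^{-j}\Lambda^{k-\frac1{2j}}
\quad\text{on }\mathcal D,\qquad|\alpha|\le j,\quad j\ge1.
\]
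The series $G=\sum_{j\ge0}G_j$ converges in $C^\infty(\mathcal D)$ and
satisfies \eqref{eq:weight}. Hence $v=v^0-G$ satisfies \eqref{eq:weight},
$\Box v=f$ and $\partial_tv|_{t=0}=0$.

\emph{Step 3. Flatness.}
Fix $K$. For $0<t<t_K$, the traces of $v$ and $\partial_zv$ on $z=0$ are
$O(\xi^{K+1})$ near $\Sigma$. There we also have
$\partial_z^2v=(\partial_t^2-\Delta_{x'})v$. It follows that all derivatives
of $v$ of order at most $K$ vanish on $\Sigma\cap\{t<t_K\}$. Apply Taylor's
formula at fixed $t$, on the segment from a nearest point of $\Sigma$ to
$x$. Since $\Lambda$ is nondecreasing along this segment,
\[
|\partial^\alpha v|\le C\Lambda^{k-\varepsilon}\varrho^{K-|\alpha|},
\qquad|\alpha|\le K.
\]
For $t\ge t_K$ this bound follows from \eqref{eq:weight}, because
$\varrho\ge\lambda(t_K)$. As $K$ is arbitrary, $v\in\mathcal Z_k$.
\end{proof}

\subsection{The nonlinear iteration}

\begin{proposition}\label{prop:approx}
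Given $k$ and $\eta>0$, there is a smooth map $u_*$ with
$\|u_*-P\|_{H^k}<\eta$ and $u_*=P$ on $\{\delta\ge\eta\}$ for which the
following holds. Let $u^*$ be the local smooth wave map with data $(u_*,0)$
at $t=0$. For small $T$ there is a smooth symmetric map
$U:(0,T]\times\R^n\to\Sp^2$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $U=u^*$ on $\{\delta\ge2t\}$, and $\mathcal E(U)=O(\lambda^\infty)$;
\item on $\mathcal C$,
\begin{equation}\label{eq:core}
|\partial_\tau^a\partial_y^b(U-Q_\lambda)|\le C\omega^a\Omega^2d^{2-|b|},
\qquad a+|b|\le1;
\end{equation}
\item $|\partial^\alpha U|\le C_\alpha\lambda^{-|\alpha|-1}$ everywhere, and
$|\partial_{t,x}U|\le C$ outside $\{|y|\le r_0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Functions supported in $\mathcal I$ are extended by zero. Conditions such as
$|Y|\ge1$ are understood to include the complement of $\mathcal I$.

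\emph{Step 1. The first error.}
On $|Y|\ge\frac12$ we have $|\zeta|\ge c\jY$. Define there
$w_0=\chi(|y|/r_0)/\zeta$. Then $w_0=O_*(\lambda/d)$, so that
\begin{equation}\label{eq:w0}
|\partial^\alpha w_0|\le C_{\alpha,\varepsilon}
\Lambda^{1-\varepsilon}\varrho^{-1-|\alpha|}.
\end{equation}
Let $\mathcal Z_j^\circ$ consist of the elements of $\mathcal Z_j$ that
vanish on $|Y|\le1$. For $v\in\mathcal Z_1^\circ$ put
\[
\mathcal R(v)=(1-\chi(2|Y|))\,\mathcal W(w_0+v).
\]
This function vanishes near $\Sigma$. By \eqref{eq:W} and
\eqref{eq:inner-res}, $\mathcal R(0)=O_*(\lambda d^{K-3})$ on $|y|\le r_0$
for every $K$. On $r_0\le|y|\le2r_0$ it is $O_*(\lambda d^{-3})$, and there
$d=\lambda^{o(1)}$. Thus $\mathcal R(0)\in\mathcal Z_1$.

For $v\in\mathcal Z_1^\circ$ and $v'\in\mathcal Z_j^\circ$ we have
\begin{equation}\label{eq:gain}
\mathcal R(v+v')-\mathcal R(v)-\Box v'\in\mathcal Z_{j+2}.
\end{equation}
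Indeed, the nonlinearity in \eqref{eq:W} is a cubic expression times
$(1+|w|^2)^{-1}$, which has bounded derivatives in $w$. Every term in a
derivative of the difference contains a factor $\partial^\alpha v'$ or its
conjugate, and at least two factors satisfying \eqref{eq:w0}. The first
factor absorbs all negative powers of $\varrho$.

\emph{Step 2. Iteration and summation.}
Suppose $v_i\in\mathcal Z_i^\circ$ have been chosen for $i<j$, and
$f_j=\mathcal R(v_1+\dots+v_{j-1})\in\mathcal Z_j$.
Proposition~\ref{prop:flat} gives $\tilde v_j\in\mathcal Z_j$ with
$\Box\tilde v_j=-f_j$. Set $v_j=(1-\chi(|Y|))\tilde v_j$. Since
$\varrho\le C\lambda$ on $|Y|\le2$, we have
$v_j-\tilde v_j\in\mathcal Z_\infty$. By \eqref{eq:gain},
$f_{j+1}\in\mathcal Z_{j+1}$. Now put
\[
v=v_1+\sum_{j\ge2}\chi\bigl((t^2+z^2)/\epsilon_j^2\bigr)v_j.
\]
Derivatives of the cutoffs cost only powers of $(t+|z|)^{-1}$. We may
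therefore take $\epsilon_j$ so small that the derivatives of order at most
$j$ of the $j$th term are bounded by $2^{-j}\Lambda^{j/2}\varrho^j$. The
part removed from each $v_j$ is supported where $\Lambda$ is bounded below,
and so lies in $\mathcal Z_\infty$. Hence
$v-\sum_{i\le j}v_i\in\mathcal Z_{j/2}^\circ$ for all $j\ge2$. Using
\eqref{eq:gain} again, we obtain
\[
v\in\mathcal Z_1^\circ,\qquad\mathcal R(v)\in\mathcal Z_\infty,\qquad
\partial_tv|_{t=0}=0.
\]

Define $\tilde U=Q(\zeta)$ on $|Y|\le1$ and $\tilde U=\Pi(w_0+v)$ on
$|Y|\ge\frac12$. The definitions agree on the overlap. On $\{\delta\le4t\}$
we have $\Lambda\le\lambda(5t)=\lambda(t)^{5^{-p}}$. Together with
\eqref{eq:inner-res} on $|Y|\le1$, this shows that
$\mathcal E(\tilde U)=O(\lambda^\infty)$ on that set.

\emph{Step 3. Matching with a smooth wave map.}
Put $u_*=\Pi\bigl(\chi(\delta/\eta_0)v(0,\cdot)\bigr)$. The function
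$v(0,\cdot)$ vanishes to infinite order on $\Gamma$. Thus $u_*$ has the
required size and support when $\eta_0$ is small. For small times write
$u^*=\Pi(w^*)$.

Let $t_0\le\eta_0/4$ be small, and consider the domain of determinacy
\[
\{0\le t\le t_0,\ t\le\delta\le4t_0-t\}.
\]
There $w_0=0$, by Lemma~\ref{lem:foliation}. The difference $v-w^*$ has zero
data and solves a linear wave system whose coefficients have bounded
derivatives of all orders, uniformly in $t_0$. The source $\mathcal R(v)$
and its derivatives are bounded by every power of $\lambda(t_0)$. Apply the
standard energy inequality to all derivatives, and then Sobolev's inequality
at time $t_0$, which costs a power of $t_0$. We conclude that
$v-w^*=O(\lambda^\infty)$ on $\{t\le\delta\le3t\}$. Define
\[
U=\tilde U\quad\text{on }\{\delta\le t\},\qquad
U=\Pi\bigl(w^*+\chi(\delta/t)(v-w^*)\bigr)\quad\text{on }\{\delta\ge t\}.
\]
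This map is smooth and satisfies (i) and (iii). On $|y|\le r_0$, (ii)
follows from \eqref{eq:inner-sharp} and $v\in\mathcal Z_1^\circ$. On the
rest of $\mathcal C$, the functions $U-P$ and $Q_\lambda-P$ and their first
derivatives are $O(\lambda^{1/2})$, whereas $d\ge r_0=\lambda^{o(1)}$. This
proves (ii) there as well.
\end{proof}

\section{Linearized energy estimates}\label{sec:energy}

We show that the linearized equation around $U$ loses only a fixed power of
$\lambda$. Let $\psi$ be a section of $U^*T\Sp^2$, that is, an
$\R^3$-valued function with $\psi\cdot U=0$. No symmetry of $\psi$ is
assumed. The covariant derivative and its curvature are
\begin{equation}\label{eq:curv}
D_\mu\psi=\partial_\mu\psi+(\psi\cdot\partial_\mu U)U,\qquad
[D_\mu,D_\nu]\psi=\psi\times(\partial_\mu U\times\partial_\nu U).
\end{equation}
The linearized operator is
\[
L\psi=D^\mu D_\mu\psi+V\psi,\qquad
V\psi=(\partial^\mu U\cdot\partial_\mu U)\psi
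-(\psi\cdot\partial^\mu U)\partial_\mu U.
\]

\subsection{Coercivity}

Let $D_S$ denote the covariant gradient along $S_\tau$, and put $dA=N\,dS$,
so that $dt\,dx=d\tau\,dA$. Set $\vartheta=\min(1,10\Omega d)$ on
$\mathcal C$ and $\vartheta=1$ elsewhere. Define
\[
\ee=|D_\nn\psi|^2+|D_S\psi|^2-(1-\vartheta^2)|D_y\psi|^2+M^2|\psi|^2.
\]
Thus the two derivatives across the string carry the weight $\vartheta$,
and all other derivatives carry the weight one.

\begin{lemma}\label{lem:coercive}
For a sufficiently large constant $K_0$, the scalar potential
$Z=\chi(2\Omega|y|)V_0-K_0M^2$ satisfies $|V\psi-Z\psi|\le CM^2|\psi|$.
Moreover, for all smooth sections with compact spatial support,
\begin{equation}\label{eq:coercive}
I(\tau):=\int_{S_\tau}\bigl(|D_\nn\psi|^2+|D_S\psi|^2-Z|\psi|^2\bigr)dA
\ge\frac12\int_{S_\tau}\ee\,dA.
\end{equation}
\end{lemma}

\begin{proof}
Outside $\mathcal C_0$, Proposition~\ref{prop:approx}(iii) and \eqref{eq:p}
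give $|V|\le CM^2$, and $\chi(2\Omega|y|)V_0\le1$. On $\mathcal C$,
\eqref{eq:Q} and \eqref{eq:core} give
\begin{equation}\label{eq:dU}
|\nn U|\le C\Omega,\qquad|\nabla_yU|\le C/d.
\end{equation}
By conformality of $Q$, they also give
\[
\sum_{i=1}^2\partial_{y_i}U\otimes\partial_{y_i}U
=V_0(\mathrm{Id}-U\otimes U)+O(\Omega^2),\qquad
B:=U\cdot(\partial_{y_1}U\times\partial_{y_2}U)=\pm V_0+O(\Omega^2),
\]
with a constant sign. The first identity implies $V=V_0+O(\Omega^2)$ on
tangent vectors. This proves the bound on $V-Z$.

For \eqref{eq:coercive} we use the linearized form of the
Belavin--Polyakov inequality \cite{BP}. Fix $\tau$ and the angular variable,
and let $\varphi$ be a Lipschitz section supported in the disc
$\Omega|y|<1$. Integration by parts and \eqref{eq:curv} give
\[
0\le\int|D_{y_1}\varphi\pm U\times D_{y_2}\varphi|^2dy
=\int\bigl(|D_y\varphi|^2\mp B|\varphi|^2\bigr)dy.
\]
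Apply this, with the appropriate sign, to $\Theta^{1/2}\varphi$, where
$\Theta=\Theta(\kappa y_1)$. Since
$|\Delta_y\Theta^{1/2}|\le C\kappa^2\le C\Omega^2$, we obtain
\begin{equation}\label{eq:BP}
\int\bigl(|D_y\varphi|^2-V_0|\varphi|^2\bigr)\Theta\,dy
\ge-C\Omega^2\int|\varphi|^2\Theta\,dy.
\end{equation}

Put $\psi_1=\cos(\pi\vartheta/2)\psi$ and $\psi_2=\sin(\pi\vartheta/2)\psi$.
We have $|\nabla_y\vartheta|\le10\Omega$ and $\vartheta^2V_0\le C\Omega^2$.
Therefore
\begin{align*}
|D_y\psi|^2&\ge|D_y\psi_1|^2+|D_y\psi_2|^2-C\Omega^2|\psi|^2,\\
|D_y\psi_2|^2-V_0|\psi_2|^2
&\ge\tfrac12\vartheta^2|D_y\psi|^2-C\Omega^2|\psi|^2.
\end{align*}
Use \eqref{eq:BP} for $\psi_1$, and integrate over $\Sp^m$ with the density
\eqref{eq:minimal}. This gives
\[
\int_{S_\tau\cap\mathcal C}\bigl(|D_y\psi|^2-V_0|\psi|^2\bigr)dA
\ge\int_{S_\tau\cap\mathcal C}
\bigl(\tfrac12\vartheta^2|D_y\psi|^2-CM^2|\psi|^2\bigr)dA.
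\]
Taking $K_0\ge C+1$ proves \eqref{eq:coercive}.
\end{proof}

\subsection{The comoving multiplier}

Set
\[
\|f\|_k=\|f\|_k(\tau)
=\sum_{|\alpha|\le k}\|\partial^\alpha f\|_{L^2(S_\tau,dx)},
\]
where the sum includes time derivatives.

\begin{proposition}\label{prop:linear}
For each integer $k\ge0$ there is $s_k$ with the following property. Let
$\psi$ be a smooth section on $\{0<\tau\le T'\}$, $T'\le T$, which has
bounded spatial support and vanishes for small $\tau$. For every $s\ge0$,
\begin{equation}\label{eq:linear}
\sup_{\tau\le T'}\lambda^{-s}\|\psi\|_{k+1}
\le C_{k,s}\sup_{\tau\le T'}\lambda^{-s-s_k}\|L\psi\|_k,
\end{equation}
where $C_{k,s}$ is independent of $\psi$ and $T'$.
\end{proposition}

\begin{proof}
\emph{Step 1. The energy.}
Define
\[
X=X_0+X_1,\qquad X_1=\omega\,\chi(20\Omega|y|)\,y\cdot\nabla_y,
\]
and consider the current
\[
\mathcal P^\mu=D^\mu\psi\cdot D_X\psi
-\tfrac12X^\mu\bigl(D^\nu\psi\cdot D_\nu\psi-Z|\psi|^2\bigr).
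\]
The field $X_1$ is tangent to $S_\tau$, so
\[
\mathcal H(\tau):=\int_{S_\tau}g(\mathcal P,\nn)\,dS
=\tfrac12I+\int_{S_\tau}N^{-1}D_\nn\psi\cdot D_{X_1}\psi\,dA.
\]
On the support of $X_1$ we have $N^{-1}|X_1|\le2\Omega|y|\le\vartheta/5$.
The last integral is thus at most $\frac1{10}\int\ee\,dA\le I/5$ in absolute
value. Consequently
\begin{equation}\label{eq:equiv}
\tfrac3{10}I\le\mathcal H\le\tfrac7{10}I,\qquad|D_X\psi|\le CN\ee^{1/2}.
\end{equation}

\emph{Step 2. The divergence of the current.}
Put
$T_{\mu\nu}=D_\mu\psi\cdot D_\nu\psi-\frac12g_{\mu\nu}D^\iota\psi\cdot D_\iota\psi$.
Direct differentiation gives
\begin{multline}\label{eq:div}
\dv\mathcal P=\bigl(L\psi+(Z-V)\psi\bigr)\cdot D_X\psi
+X^\nu D^\mu\psi\cdot[D_\mu,D_\nu]\psi\\
+\tfrac12T^{\mu\nu}(\mathcal L_Xg)_{\mu\nu}+\tfrac12(XZ+Z\dv X)|\psi|^2.
\end{multline}
Let $b(\tau)=2m\beta/R=O(1/\tau)$. We claim that
\begin{equation}\label{eq:claim}
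\dv\mathcal P=L\psi\cdot D_X\psi
-\frac b2\bigl(|D_\nn\psi|^2+|D_S\psi|^2-Z|\psi|^2\bigr)+O(\omega\ee).
\end{equation}
Since $NM=\omega$, the term containing $Z-V$ is $O(\omega\ee)$ by
Lemma~\ref{lem:coercive} and \eqref{eq:equiv}.

Write $X_1=a\,y\cdot\nabla_y$. From \eqref{eq:metric},
\begin{equation}\label{eq:Lie}
\tfrac12\mathcal L_Xg=-(X\log N)N^2d\tau^2+d(ay)\cdot dy
+(X\log\rho)\rho^2g_{\Sp^m}\qquad\text{on }\mathcal C.
\end{equation}
Here $X\log N$, $X\log\rho$ and $\nabla_y(ay)$ are $O(\omega)$, and
$N^{-1}|\partial_\tau(ay)|\le C\Omega|y|/\tau\le C\omega\vartheta$. Together
with \eqref{eq:p}, this shows that $\mathcal L_Xg$, $\dv X$ and $X\log M$
are $O(\omega)$ everywhere, in adapted frames. The part $-K_0M^2$ of $Z$
therefore contributes $O(\omega\ee)$.

Outside $\mathcal C_0$ we have $\vartheta\ge\frac12$, so $\ee$ controls all
first derivatives of $\psi$. The frame derivatives of $U$ are $O(M)$, and
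$|XU|\le CNM=C\omega$. The function $\chi(2\Omega|y|)V_0$ and its derivative
along $X$ are $O(\lambda)$. Hence every term of \eqref{eq:div} and
\eqref{eq:claim} other than $L\psi\cdot D_X\psi$ is $O(\omega\ee)$ there.

On $\mathcal C_0$ we have $X=\partial_\tau+\omega y\cdot\nabla_y$, and so
\[
XQ_\lambda=0,\qquad XV_0=-2\omega V_0,\qquad
\dv X=2\omega+b+X\log\Theta(\kappa y_1)=2\omega+b+O(\omega\vartheta^2).
\]
The last equality uses $\Theta'(0)=0$. By \eqref{eq:core},
$|XU|\le C\omega\Omega^2d^2$. With \eqref{eq:curv} and \eqref{eq:dU}, this
bounds the curvature term by
\[
C\omega\Omega|\psi|\bigl(\Omega d\,|D_y\psi|+|D_\nn\psi|\bigr)\le C\omega\ee.
\]
By \eqref{eq:Lie} with $a=\omega$, and by $\vartheta^2V_0\le C\Omega^2$,
\begin{align*}
\tfrac12T^{\mu\nu}(\mathcal L_Xg)_{\mu\nu}
&=(\omega-\tfrac12\dv X)|D_y\psi|^2+O(\omega\ee)
=-\tfrac b2|D_y\psi|^2+O(\omega\ee),\\
\tfrac12(XV_0+V_0\dv X)|\psi|^2&=\tfrac b2V_0|\psi|^2+O(\omega\ee).
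\end{align*}
The bracket in \eqref{eq:claim} differs from $|D_y\psi|^2-V_0|\psi|^2$ by
$O(\ee)$. This proves the claim.

\emph{Step 3. Integration.}
The divergence theorem gives $\mathcal H'=-\int_{S_\tau}\dv\mathcal P\,dA$.
Since $b$ is constant on each slice, the middle term of \eqref{eq:claim}
integrates to $-bI/2$. By \eqref{eq:coercive}, \eqref{eq:equiv} and
Lemma~\ref{lem:foliation}, there is a constant $A>0$ such that
\[
\mathcal H'\le2A\omega\mathcal H+C\lambda^{-1}\|L\psi\|_0\,\mathcal H^{1/2}.
\]
As $\omega=\lambda'/\lambda$ and $\psi$ vanishes for small $\tau$,
\[
\mathcal H(\tau)^{1/2}
\le C\lambda(\tau)^A\int_0^\tau\lambda^{-A-1}\|L\psi\|_0\,d\tau'.
\]
We also have $\|\psi\|_1\le C\lambda^{-3}\mathcal H^{1/2}$, because
$\vartheta\ge\lambda$ and $|\partial_{t,x}U|\le C\lambda^{-2}$. This proves
\eqref{eq:linear} for $k=0$, with $s_0=A+4$.

\emph{Step 4. Higher derivatives.}
Let $D^\alpha$ be a product of $k\ge1$ Cartesian covariant derivatives. By
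\eqref{eq:curv}, the commutator $[L,D^\alpha]$ has order at most $k$. Its
coefficients are polynomials in $U$ and its derivatives. By
Proposition~\ref{prop:approx}(iii),
\[
\|LD^\alpha\psi\|_0\le C\lambda^{-C_k}\bigl(\|L\psi\|_k+\|\psi\|_k\bigr),
\qquad
\|\psi\|_{k+1}\le C\sum_{|\alpha|=k}\|D^\alpha\psi\|_1
+C\lambda^{-C_k}\|\psi\|_k.
\]
Apply the case $k=0$ to $D^\alpha\psi$. Then estimate $\|\psi\|_k$ by the
case $k-1$, with $s+s_0+C_k$ in place of $s$. This gives \eqref{eq:linear}
with $s_k=s_{k-1}+s_0+C_k$.
\end{proof}

\section{The exact solution and its singular limit}\label{sec:limit}

We correct $U$ to a wave map and compute its energy near $\Gamma$. Scaling
and time reversal then give the main results.

\subsection{Construction from the singular time}

\begin{proposition}\label{prop:exact}
For small $T$ there is a smooth wave map $u$ on $(0,T]\times\R^n$ such that
$u-U=O(\lambda^\infty)$ and $u=u^*$ on $\{\delta\ge2t\}$.
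\end{proposition}

\begin{proof}
\emph{Step 1. The equation for the correction.}
Let $u=(U+\psi)/|U+\psi|$ with $\psi\cdot U=0$. Put
\[
\mathsf a^\mu=\frac{2\psi\cdot\partial^\mu\psi}{1+|\psi|^2},\qquad
\Xi=\Box(U+\psi)-\mathsf a^\mu\partial_\mu(U+\psi).
\]
Then $\partial^\mu(u\times\partial_\mu u)=(1+|\psi|^2)^{-1}(U+\psi)\times\Xi$.
Thus $u$ is a wave map exactly when the component of $\Xi$ orthogonal to $U$
equals $(\Xi\cdot U)\psi$. Using
$U\cdot\Box\psi=-2\partial^\mu U\cdot\partial_\mu\psi-\psi\cdot\Box U$, we
can write this condition as $L\psi=\mathcal N(\psi)-\mathcal E(U)$, where
\[
\mathcal N(\psi)
=\mathsf a^\mu\bigl(\partial_\mu U+D_\mu\psi+(\psi\cdot\partial_\mu U)\psi\bigr)
-\bigl(2\partial^\mu U\cdot\partial_\mu\psi+\psi\cdot\Box U\bigr)\psi.
\]
This expression is orthogonal to $U$ and at least quadratic in
$(\psi,\partial\psi)$.

By Lemma~\ref{lem:foliation} and Sobolev's inequality,
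$\|f\|_{L^\infty(S_\tau)}\le C\lambda^{-1}\|f\|_{\lfloor n/2\rfloor+1}$. Let
$k\ge n+4$. In each term of a derivative of $\mathcal N$ of order at most
$k$, all factors involving $\psi$ but one have at most $k/2+1$ derivatives.
Estimating those factors in $L^\infty$, we obtain
\begin{equation}\label{eq:quadratic}
\|\mathcal N(\psi)\|_k\le C\lambda^{-c_k}\|\psi\|_{k+1}^2
\qquad\text{if }\|\psi\|_{k+1}\le1.
\end{equation}

\emph{Step 2. Uniform bounds.}
For small $\epsilon>0$, solve
\begin{equation}\label{eq:truncated}
L\psi_\epsilon=\mathcal N(\psi_\epsilon)-(1-\chi(\tau/\epsilon))\mathcal E(U),
\qquad\psi_\epsilon=0\quad\text{for }\tau\le\epsilon.
\end{equation}
The bundle $U^*T\Sp^2$ is trivial. In an orthonormal frame,
\eqref{eq:truncated} is a semilinear wave system with smooth coefficients.
We use the classical local theory \cite[Chapter~VI]{Hormander}: a smooth
solution exists and continues as long as its $C^1$ norm is bounded, and such
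a bound propagates all higher Sobolev bounds. By finite speed of
propagation, $\psi_\epsilon$ is supported in $\{\delta\le2t\}$.

The source is $O(\lambda^\infty)$ uniformly in $\epsilon$, since derivatives
of the cutoff are bounded by powers of $1/\tau$. Fix $k\ge n+4$ and
$s\ge s_k+c_k+1$. Suppose that $\|\psi_\epsilon\|_{k+1}\le\lambda^s$ for
$\tau\le T'$. By \eqref{eq:quadratic},
$\|L\psi_\epsilon\|_k\le C\lambda^{s+1+s_k}$ on this interval.
Proposition~\ref{prop:linear} gives
\[
\|\psi_\epsilon\|_{k+1}\le C_{k,s}\lambda^{s+1}\le\tfrac12\lambda^s,
\]
provided $T'\le T_{k,s}$, where $T_{k,s}>0$ is independent of $\epsilon$.
By continuity, the solution exists and satisfies this bound for
$\tau\le T_{k,s}$.

\emph{Step 3. Passage to the limit.}
Fix one admissible pair $(k,s)$, and let $T_1$ be the corresponding time.
For every other admissible pair, Step~2 applies on
$\tau\le\min(T_1,T_{k,s})$. On the remaining compact interval, the uniform
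$C^1$ bound propagates the higher estimates. Hence
$\psi_\epsilon=O(\lambda^\infty)$ on $\{0<\tau\le T_1\}$, uniformly in
$\epsilon$. A subsequence converges in $C^\infty_{\rm loc}$ to a section
$\psi=O(\lambda^\infty)$ satisfying $L\psi=\mathcal N(\psi)-\mathcal E(U)$.
The corresponding map $u$ has the stated properties for $t\le T_1/2$.
\end{proof}

\subsection{Energy concentration}

\begin{proposition}\label{prop:concentration}
As $t\downarrow0$, the solution of Proposition~\ref{prop:exact} satisfies
\[
e(u(t))\,dx\overset{*}{\rightharpoonup}
\tfrac12|\nabla u_*|^2dx+4\pi|\Sp^m|\,\sigma_\Gamma.
\]
\end{proposition}

\begin{proof}
Let $\mathcal B_t\subset\R^n$ be the section of $\{|y|\le r_0\}$ at time
$t$. Since $r_0$ is smaller than every power of $\tau$,
Propositions~\ref{prop:approx} and~\ref{prop:exact} imply
\begin{equation}\label{eq:gradient}
\partial_{t,x}u=\mathbf1_{\mathcal B_t}\,\partial_{t,x}Q_\lambda+O(1).
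\end{equation}
On $\{\delta\ge2t\}$ we have $u=u^*$, which gives the absolutely continuous
part of the limit. The set $\{\delta\le2t\}$ has vanishing volume, so the
term $O(1)$ tends to zero in $L^2$ there.

Apply the chain rule to $Q_\lambda$. By \eqref{eq:Q}, the terms containing
$\partial_\tau Q_\lambda$ are $O(\tau^{-C}\lambda/d)$, and they also tend to
zero in $L^2(\mathcal B_t)$. By \eqref{eq:metric}, the remaining terms have
energy density
\[
\tfrac12(\gamma^2\beta^2+\gamma^2+1)V_0=\gamma^2V_0.
\]
On $\mathcal B_t$, the difference $\tau-t$ is smaller than every power of
$t$. Thus $\lambda(\tau)/\lambda(t)\to1$, $r_0(\tau)/r_0(t)\to1$ and
$\gamma\rho^m\to1$ uniformly. At fixed $t$ we have $d\rho\,dz=\gamma^{-1}dy$.
It follows that
\[
\int_{\mathcal B_t}\gamma^2V_0\,dx
=|\Sp^m|\int_{|y|\le r_0}\gamma\rho^m\,
\frac{4\lambda^2}{(\lambda^2+|y|^2)^2}\,dy\longrightarrow4\pi|\Sp^m|.
\]
This density is invariant under rotations of $x'$, and $\mathcal B_t$
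shrinks to $\Gamma$. Its limit is therefore a multiple of $\sigma_\Gamma$.
\end{proof}

\subsection{Completion of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma_i$ have radius $\mathsf r_i\ge0$. Choose $a_i>0$ with
$4\pi|\Sp^m|a_i^m=E_i$, and put $R_0=\mathsf r_i/a_i$. The hypothesis on
$E_i$ says that $R_0\le1$. Take the solution of Proposition~\ref{prop:exact}
for this value of $R_0$. The dilation $u(t/a_i,x/a_i)$ multiplies lengths by
$a_i$ and energies by $a_i^m$. After a Euclidean motion, the solution
concentrates the energy $E_i$ uniformly on $\Gamma_i$, by
Proposition~\ref{prop:concentration}.

By Proposition~\ref{prop:approx}, its terminal map can be made arbitrarily
close to $P$ in $H^k$ and equal to $P$ outside any neighbourhood of
$\Gamma_i$. Choose these neighbourhoods with disjoint closures. On a short
common interval $(0,T]$, the $q$ solutions then differ from $P$ on disjoint
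compact sets, and together they define one wave map. Replace $t$ by $T-t$.
This gives (ii). Assertion (i) holds because, near each point of
$\{T\}\times(\R^n\setminus\bigcup_i\Gamma_i)$, the solution coincides with
the smooth wave map having data $(u_*,0)$ at time $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Here $R_0=0$, and $s$ is the time variable of the construction. The profile
follows from \eqref{eq:contraction} and \eqref{eq:core}. By
\eqref{eq:gradient},
\[
|\nabla u|=(1+\gamma^2)^{1/2}V_0^{1/2}+O(s^{-C})\quad\text{on }\mathcal B_s,
\]
and $\nabla u$ is bounded elsewhere. The maximum is
$(2+o(1))\gamma(s)/\lambda(s)$, and $\gamma(s)=(1+o(1))s^{-m}$. This proves
(i). For small $s$ we have $\mathcal B_s\subset\{cs<|x|<s\}$, which gives
(ii).

If the norm in (iii) were bounded along a sequence $t_j\uparrow T$, then
Rellich's theorem would give a subsequence along which
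$\partial_{t,x}u(t_j)$ converges in $L^2$. The limit in \eqref{eq:measure}
would be absolutely continuous, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuation}]
By Tao's theorem \cite{Tao}, smooth sphere-valued data that are constant
outside a compact set and small in $\dot H^{n/2}\times\dot H^{n/2-1}$
generate a global smooth wave map. Let $u^*$ be this solution for the data
$(u_*,0)$ at time $T$. By uniqueness, it is even about $t=T$. Set
$u(T)=u_*$. For $t>T$, define the first extension by $u(t)=u^*(t)$ and the
second by $u(t)=u(2T-t)$. Both agree with $u^*$ near each point of
$\{T\}\times(\R^n\setminus\bigcup_i\Gamma_i)$, so they are smooth there.

The energy is bounded. As $t\to T$ from either side,
$u\times\partial_tu\rightharpoonup0$ in $L^2$. Thus
$\partial^\mu(u\times\partial_\mu u)=0$ holds across $t=T$. The local energy
identity holds for $t\ne T$, and the flux $\partial_tu\cdot\nabla u$ is
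bounded in $L^1_x$. The left side of \eqref{eq:defect} is therefore
$\delta_T$ times the jump of the measure $e(u(t))\,dx$ at $T$. By
\eqref{eq:measure}, this jump is $-\sum_iE_i\sigma_{\Gamma_i}$ for the first
extension and zero for the second.
\end{proof}

\end{document}
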